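\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linktocpage=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Sharp local well-posedness for incompressible\\ hyperelastic materials in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for a two-dimensional incompressible elastic body with a general stored energy. Energy methods give local well-posedness when the velocity and the deformation gradient have $s>2$ derivatives in $L^2$. Andersson and Kapitanski lowered the requirement for existence and uniqueness to $s>7/4$ for the neo-Hookean material, and suggested that an analogous result holds for other hyperelastic materials. We prove existence, uniqueness and continuous dependence for $s>7/4$, with data of any size, for every material whose slowness curve has positive curvature. This includes every isotropic material with positive shear modulus, as long as the strain is moderate. The exponent is sharp: norm inflation occurs for $1\le s<7/4$ as soon as one shear wave is genuinely nonlinear. The curvature hypothesis cannot be omitted. The result is an analogue of the Smith--Tataru theorem for a nonlocal system whose characteristic cone does not come from a Lorentzian metric. The proof rests on a factorization valid for convex cones, and on wave packets carried by slightly displaced characteristic surfaces. It uses no energy estimates on those surfaces.
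\end{abstract}

\tableofcontents

\section{Introduction}

The motion of an incompressible body filling the plane is a family of area preserving maps $\xi\mapsto x(t,\xi)$. For a hyperelastic material, the motions are the critical points of the action
\[
\iint \frac12\Big|\frac{\partial x}{\partial t}\Big|^2-W(F)\;d\xi\,dt,\qquad F=\frac{\partial x}{\partial\xi}\in SL(2,\R).
\]
The stored energy $W$ is a smooth function on an open subset of $SL(2,\R)$. We work in the Euler picture, where the velocity $v$ and the deformation gradient $F$ are functions of $(t,x)$. They satisfy
\be\label{el}
\partial_tv+v\cdot\nabla v+\nabla\mathsf p=\dive\big(DW(F)F^T\big),\qquad
\partial_tF+v\cdot\nabla F=(\nabla v)F,
\ee
together with the constraints
\be\label{con}
\dive v=0,\qquad \curl F^{-1}=0,\qquad \det F=1.
\ee
The curl is taken row by row. The way $W$ is extended off $SL(2,\R)$ affects only the pressure $\mathsf p$. We call a pair $(v,F)$ \emph{admissible} if it satisfies \eqref{con}. We fix a constant matrix $A\in SL(2,\R)$ and measure $(v,F-A)$ in $H^s(\R^2)$.

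A plane wave with wave vector $k\ne0$ shears the state $F$ along the line $F_\theta$ below, and has frequency $c(F,k)$:
\be\label{speed}
F_\theta=\Big(I+\theta\,\frac{k^\perp\otimes k}{|k|}\Big)F,\qquad
c(F,k)^2=\frac{d^2}{d\theta^2}W(F_\theta)\Big|_{\theta=0}.
\ee
The material is \emph{strongly elliptic} at $F$ if $c(F,k)^2>0$ for all $k\neq0$. We then take $c>0$, and call $\{k:c(F,k)=1\}$ the \emph{slowness curve}. In general it is a quartic. The wave is \emph{genuinely nonlinear} if the third derivative of $W(F_\theta)$ at $\theta=0$ is not zero. We denote by $\mathcal G$ the open set of strongly elliptic states whose slowness curve has positive curvature:
\be\label{convex}
\partial_k^2c(F,k)[k^\perp,k^\perp]>0\qquad\text{for all }k\ne0.
\ee

Local existence of smooth solutions for strongly elliptic materials goes back to Ebin and Saxton \cite{ES}. Energy methods require $s>s_{crit}=2$, and for the ideal fluid this restriction is necessary \cite{BL}. For the neo-Hookean energy $W=\frac12|F|^2$, Andersson and Kapitanski \cite{AK} went below $s_{crit}$ in dimensions two and three. In the plane they obtained existence and uniqueness for $s>7/4$, and continuous dependence for $s\ge(7+\sqrt{65})/8$, under an additional H\"older condition on the data. They expressed the belief that an analogous result holds for more general hyperelastic systems. The neo-Hookean theory has since been improved by means of a null form. H.~Zhang \cite{Zh} reached $s>3/2$, and $s>1$ for small data. Z.~Zhang and Zhou \cite{ZZ} treated small data in the critical Besov space.

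All of these improvements use the fact that neo-Hookean waves travel at constant speed in Lagrangian coordinates. For a general $W$ the speed depends on the solution, and we know of no published result for \eqref{el} with $s\le2$. The natural comparison is with quasilinear wave equations. There Bahouri and Chemin \cite{BC} and Tataru \cite{Ta} went below the classical exponent, with $s>11/6$ in the plane in \cite{Ta}. The Strichartz estimates used there lose derivatives, and the loss is real for general rough metrics \cite{ST0}. Klainerman and Rodnianski \cite{KR} reduced it by using the equation satisfied by the metric. Smith and Tataru \cite{ST} removed it and reached $s>7/4$ in the plane. For compressible elasticity, An, Chen and Yu \cite{ACYu} treat a class of three-dimensional materials whose equations split into wave equations for Lorentzian metrics.

Two features keep \eqref{el} outside this theory. Its characteristic cone is not quadratic, so there is no acoustic metric. In addition, the pressure acts instantaneously and contributes a term without sign to the energy flux, whereas \cite{ST} relies on energy estimates along characteristic surfaces.

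We deal with these two points as follows. Along a ray, the curvature $\kappa$ of a wave front obeys a Riccati equation. The source is a second derivative of the solution in the direction $e$ tangent to the front. Let $\tau(k)$ be the dispersion relation and $V$ the velocity of the ray. Condition \eqref{convex} makes
\be\label{quot}
\frac{(e\cdot k)^2}{\tau(k)-V\cdot k}
\ee
a smooth symbol of order one. The source is therefore a derivative along the ray, up to quadratic terms. This replaces the decomposition of the Ricci curvature in \cite{KR,ST}. It gives $\kappa=K+\varrho$, where $K$ is a single function of time, position and slope, common to all fronts, and $\varrho$ has an integrable derivative along the rays.

As in \cite{ST}, we then build wave packets from measures on fronts and count their overlaps. However, we first move each front by less than a wavelength, so that its curvature becomes exactly $K$. The rough factors in the error of a packet are then restrictions of functions that do not depend on the packet. Such errors can be summed by Plancherel's theorem, and no regularity along the fronts is needed.

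Section~\ref{sec:energy} contains the energy estimates. In Section~\ref{sec:inter} we reduce the system to a scalar equation and construct $K$. The Strichartz estimate is proved in Section~\ref{sec:str}. Sections~\ref{sec:low} and~\ref{sec:ill} complete the proofs of the following results.

\begin{theorem}\label{main}
Let $s>7/4$ and $R>0$. Let $\mathcal C\subset\mathcal G$ be compact, with $A\in\mathcal C$. There is $T>0$ with the following property. If $(v_0,F_0)$ is admissible, $F_0$ takes values in $\mathcal C$, and $\|(v_0,F_0-A)\|_{H^s}\le R$, then \eqref{el}, \eqref{con} has a solution with these data such that $F$ takes values in $\mathcal G$ and
\[
(v,F-A)\in C([0,T];H^s),\qquad \nabla(v,F)\in L^4([0,T];L^\infty).
\]
It is unique in this class, also if $L^4$ is replaced by $L^1$. On this set of data the solution map is continuous from $H^s$ to $C([0,T];H^s)$, and Lipschitz from $L^2$ to $C([0,T];L^2)$.
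\end{theorem}

\begin{theorem}\label{ill}
Suppose that the material is strongly elliptic at $A$, and that the wave with unit wave vector $k_0$ is genuinely nonlinear at $A$. Let $m\ge2$ be such that
\be\label{flat}
c(A,k_0+\theta k_0^\perp)=c_1+c_2\theta+O(|\theta|^m),
\ee
and let $1\le s<2-\frac1{2m}$. For every $\eta>0$ there is a smooth solution of \eqref{el}, \eqref{con} on an interval $[0,t_1]$, with $t_1<\eta$, such that
\[
F(0)\equiv A,\qquad \|v(0)\|_{H^s}<\eta,\qquad \|v(t_1)\|_{H^s}>1/\eta .
\]
\end{theorem}

One can always take $m=2$, which gives $s<7/4$. At a point of zero curvature one can take $m=3$, which gives $s<11/6$.

\begin{corollary}\label{iso}
Let $W(F)=\mathcal W(|F|^2)$ be isotropic, with $\mathcal W$ smooth and $\mathcal W'(2)>0$.
\begin{enumerate}
\item[(a)] The set $\mathcal G$ contains a neighborhood of $SO(2)$.
\item[(b)] Unless $\mathcal W$ is affine near $2$, that is, unless the material is neo-Hookean at small strains, there are states $A$ arbitrarily close to $I$ at which norm inflation occurs for all $1\le s<7/4$.
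\item[(c)] The energy $W=|F|^4$ is strongly elliptic everywhere, and there is a state $A$ at which norm inflation occurs for all $1\le s<15/8$.
\end{enumerate}
\end{corollary}

We do not treat the endpoint $s=7/4$. Nor do we treat three dimensions, where there are two families of shear waves and the analogue of \eqref{quot} is singular.

\section{Above the critical regularity: energy estimates}\label{sec:energy}

We write $\|\cdot\|_r$ for the $L^r(\R^2)$ norm, $\|\cdot\|$ for the $L^2$ norm, and $D=-i\nabla$. For dyadic $\lambda\ge1$, $f_{\le\lambda}$ is the usual smooth truncation to frequencies $|k|\le2\lambda$. We put $f_\lambda=P_\lambda f=f_{\le\lambda}-f_{\le\lambda/2}$ for $\lambda>1$, and $P_1f=f_{\le1}$. A solution is called \emph{smooth} if $(v,F-A)$ is continuous in time with values in every $H^r$. This section uses only strong ellipticity.

\subsection{A symmetric form of the equations}

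Put $Y=F^{-1}$, $U=(v,Y)$ and $\bar U=(0,A^{-1})$. Up to signs, $Y$ and $F$ have the same entries. Fix a compact set $\mathcal Y$ of inverses of strongly elliptic states. For $2\times2$ matrices near $\mathcal Y$ define
\[
\Phi(Y)=W\big(\sqrt{\det Y}\;Y^{-1}\big)+N(\det Y-1)^2 .
\]
Let $Y\in\mathcal Y$ and $Z=Y\zeta\otimes k$. If $\zeta\perp k$, then $Y+\theta Z$ has determinant one and inverse $(I-\theta\zeta\otimes k)F$. Hence
\be\label{LH}
D^2\Phi(Y)[Z,Z]=c^2|\zeta|^2\qquad(\zeta\perp k).
\ee
For general $\zeta$, the last term of $\Phi$ contributes $2N(k\cdot\zeta)^2$ to the left side. By compactness we can fix $N$ so large that $D^2\Phi(Y)$ is positive on all matrices of rank one, for all $Y$ in a compact neighborhood $\mathcal Y'$ of $\mathcal Y$ in the space of matrices. We use \eqref{LH} to define $c$ on $\mathcal Y'$.

If we extend $W$ by $W(F)=\Phi(F^{-1})$, then $DW(F)F^T=-Y^TD\Phi(Y)$. With the Leray projection $\mathbb P$, the system \eqref{el} becomes
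\be\label{cons}
\partial_tv+\mathbb P\dive\big(v\otimes v+Y^TD\Phi(Y)\big)=0,\qquad \partial_tY+\nabla(Yv)=0 .
\ee
Since $\curl Y=0$, we have $\dive(Y^TD\Phi)=Y^T\dive D\Phi+\nabla\Phi$. Let $\mathcal P$ act as $\mathbb P$ on the first component and as the identity on the second. Then \eqref{cons} reads
\be\label{sys}
\partial_tU+\mathcal P\mathcal A^j(U)\partial_jU=0,
\ee
where, for $\dot U=(\dot v,Z)$ and $C^{jl}_{ab}=\partial^2\Phi/\partial Y^a_j\partial Y^b_l$,
\be\label{A}
\mathcal A^j(U)\partial_j\dot U=\Big(v\cdot\nabla\dot v^i+Y^a_iC^{jl}_{ab}(Y)\,\partial_jZ^b_l,\quad v\cdot\nabla Z^a_j+Y^a_i\,\partial_j\dot v^i\Big).
\ee
Repeated indices are summed.

\subsection{Energy estimates}

Set $B(t)=1+\|\nabla U(t)\|_\infty$. Suppose that $\dive\dot v=0$, $\curl Z=0$ and $\partial_t\dot U+\mathcal P\mathcal A^j(U)\partial_j\dot U=f$. Consider
\[
E=\int|\dot v|^2+D^2\Phi(Y)[Z,Z]\,dx .
\]
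In $dE/dt$ the projection drops out, and the two cross terms add up to $-2\int Y^a_iC^{jl}_{ab}\,\partial_j(\dot v^iZ^b_l)$. Integration by parts gives
\be\label{E}
|dE/dt|\lesssim\|\nabla U\|_\infty\|\dot U\|^2+\|f\|\,\|\dot U\|.
\ee
We say that $Y$ is \emph{$r_0$-tame} if it takes values in $\mathcal Y'$ and oscillates by at most $c_0$ on each disc of radius $r_0$. Here $c_0>0$ is a small constant depending on $\Phi$ and $\mathcal Y'$. For such $Y$, G\aa rding's inequality gives
\be\label{garding}
E+C(r_0)\|Z\|_{H^{-1}}^2\simeq\|\dot U\|^2 .
\ee
To obtain this form, write $Z=Z_{\le1}+\nabla z$ and note that $\|Z_{\le1}\|+\|z\|\lesssim\|Z\|_{H^{-1}}$.

\begin{lemma}\label{energy}
Let $U$ be a smooth solution with $Y$ $r_0$-tame, and let $r\ge1$. Then
\be\label{Hr}
\|U(t)-\bar U\|_{H^r}\le C_0\|U(0)-\bar U\|_{H^r}\exp\Big(C\int_0^tB\Big).
\ee
If $U,U'\in\bar U+C([0,T];H^s)$, $s>1$, are two solutions with $Y,Y'$ $r_0$-tame and $B,B'\in L^1$, then
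\be\label{diff}
\|U(t)-U'(t)\|\le C_0\|U(0)-U'(0)\|\exp\Big(C\int_0^t(B+B')\Big).
\ee
The constant $C_0$ depends only on $\Phi,\mathcal Y',r_0$. The constant $C$ depends also on $r$ and on the suprema of the velocities.
\end{lemma}

\begin{proof}
For \eqref{Hr} take $\dot U=(1-\Delta)^{r/2}(U-\bar U)$. The Kato--Ponce inequality \cite{KP} and Moser's composition estimate give $\|f\|\lesssim B\|\dot U\|$. For \eqref{diff} take $\dot U=U-U'$. Then $f=\mathcal P(\mathcal A^j(U')-\mathcal A^j(U))\partial_jU'$, so $\|f\|\lesssim B'\|\dot U\|$. In both cases the second equation in \eqref{cons} gives $\|\partial_tZ\|_{H^{-1}}\lesssim\|\dot U\|$. Now use \eqref{E}, \eqref{garding} and Gronwall's inequality.
\end{proof}

Smooth admissible data with $Y\in\mathcal Y$ have a local smooth solution. We recall the argument. Add $\mu\Delta U$ to the right side of \eqref{cons}. The resulting semilinear parabolic system is locally solvable and preserves $\dive v=0$ and $\curl Y=0$. By \eqref{garding}, applied to $\partial_j\dot U$, the new terms in $dE/dt$ are bounded above by $\mu\,C(\|U\|_{C^2})\|\dot U\|^2$. All $H^r$ norms are therefore bounded, uniformly in $0<\mu<1$, on an interval determined by the $H^4$ norm of the data. Letting $\mu\to0$ gives a solution of \eqref{cons}. It is admissible because $\det Y$ is transported by $v$. By \eqref{Hr}, it can be continued as long as $Y$ stays in $\mathcal Y$ and remains $r_0$-tame, and $\|v\|_\infty$ and $\int B$ stay bounded.

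\subsection{The symbol}\label{sec:symbol}

Let $L(U,k)=\mathcal P(k)\mathcal A^j(U)k_j$. Let $\Pi(k)$ be the orthogonal projection onto the three-dimensional space of pairs $(\dot v,Y\zeta\otimes k)$ with $\dot v\perp k$. This space does not depend on $Y$. The first two constraints in \eqref{con} give $U_\lambda=\Pi(D)U_\lambda$ for $\lambda>1$.

On the range of $\Pi(k)$, the matrix $L-v\cdot k$ acts by
\[
(\dot v,\zeta)\mapsto(\mathbb P(k)Q\zeta,\dot v),\qquad\text{where }Q\zeta\cdot\zeta=D^2\Phi(Y)[Y\zeta\otimes k,Y\zeta\otimes k],\quad Q=Q^T .
\]
So $L$ has three simple eigenvalues there, $\tau_0=v\cdot k$ and $\tau_\pm=v\cdot k\pm c$. Let $\pi_0,\pi_\pm$ be the spectral projections, composed on the right with $\Pi$. They are real, smooth in $(U,k)$ for $k\ne0$, and homogeneous of degree zero. They satisfy
\be\label{proj}
\pi_0+\pi_++\pi_-=\Pi,\qquad \pi_\pm L\Pi=\tau_\pm\pi_\pm,\qquad \pi_-(U,k)=\pi_+(U,-k).
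\ee
The functional $k\cdot\zeta=\tr(Y^{-1}Z)$ is a left eigenvector for $\tau_0$. Hence there is a smooth vector $r_0(U,k)$ of degree zero such that
\be\label{pi0}
\pi_0(U,k)(\dot v,Z)=r_0(U,k)\,\tr(Y^{-1}Z)\qquad\text{on the range of }\Pi(k).
\ee

\section{Intermezzo}\label{sec:inter}

By Lemma~\ref{energy}, the main task is to bound $\int B\,dt$. In this section we prepare for that. We assume that $s>7/4$, that $\mathcal Y$ consists of inverses of states in $\mathcal G$, and that $U$ is a smooth admissible solution on $[0,T]$ with
\be\label{boot}
T\le1,\qquad Y(t,x)\in\mathcal Y,\qquad \sup_t\|U(t)-\bar U\|_{H^s}\le M,\qquad\int_0^TB^3\,dt\le1 .
\ee
We shrink $\mathcal Y'$ so that \eqref{convex} holds on it. Constants may depend on $s$, $M$ and $\mathcal Y$.

Fix $0<\epsilon<1/6$ with $2\epsilon<s-7/4$. Let $\lambda$ be large and dyadic. Choose a dyadic $\nu\simeq\lambda^{1-\epsilon}$ and put
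\[
G=U_{\le\nu}.
\]
Since $H^s\subset C^{3/4}$, the matrix component of $G$ lies in $\mathcal Y'$. With $d=|x-x'|+\nu^{-1}$ we have
\be\label{G}
\begin{gathered}
|U(t,x')-G(t,x)|\lesssim\min(Bd,\,d^{3/4}),\\
\|\nabla G\|_\infty\lesssim\min(B,\lambda^{1/4}),\qquad\|\partial_tG\|_\infty\lesssim B\log\lambda .
\end{gathered}
\ee
For the last bound, \eqref{sys} gives $\|\partial_tU_\mu\|_\infty\lesssim B$ for $\mu>1$, and $\|\partial_tU_{\le1}\|_\infty\lesssim\|\partial_tU\|\lesssim1$.

\subsection{Reduction to a scalar equation}

For a symbol $a(U,k)$, the expression $a(G,D)f$ at the point $(t,x)$ is computed with the first argument frozen at $G(t,x)$. If $a$ is smooth and compactly supported in $k$, we write $\Op(a)=a(G,D/\lambda)$. Its kernel is $\lambda^2\check a(G(t,x),\lambda(x-x'))$. Schur's test gives the following operator bounds on $L^2$ and on $L^\infty$:
\be\label{calc}
\|\Op(a)\|\lesssim1,\qquad
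\|\Op(a)\Op(b)-\Op(ab)\|+\|\Op(a)^*-\Op(a^*)\|\lesssim\lambda^{-1}\|\nabla G\|_\infty .
\ee

The constraint $\det Y=1$ makes the component along $\pi_0$ quadratic.

\begin{lemma}\label{zero}
Let $a(k)$ be a smooth scalar symbol, homogeneous of degree $j$. For $1<\mu\le\lambda$ and $\mu'=\min(\mu,\nu)$,
\[
|(a\pi_0)(G,D)U_\mu|\lesssim\mu^j\min\big(B^2\mu'^{-2},\ \mu'^{-3/2}\big).
\]
\end{lemma}

\begin{proof}
Let $Y_*$ be the matrix component of $G(t,x)$. Then
\[
1=\det Y=\det Y_*\,\big(1+\tr(Y_*^{-1}(Y-Y_*))\big)+\det(Y-Y_*).
\]
So $\tr(Y_*^{-1}Y)$ differs from a constant by $O(|Y-Y_*|^2)$. The kernel of $(ar_0)(G(t,x),D)P_\mu$ has mean zero and decays rapidly at scale $1/\mu$. The claim follows from \eqref{pi0} and \eqref{G}.
\end{proof}

Write $\tau=\tau_+$ and $\Omega=\{k:\frac14<k_1<4,\ |k_2|<k_1\}$. Fix a real $\chi_*\in C_c^\infty(\R^2\setminus0)$ equal to $1$ on $\Omega$, and put
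\be\label{H}
\mathcal H=\lambda\Op(\chi_*\tau).
\ee

\begin{lemma}\label{half}
Let $\chi_0\in C_c^\infty(\Omega)$ and $u=\Op(\chi_0\pi_+)U_\lambda$. Then
\[
\|u\|\lesssim\lambda^{-s},\qquad\|(\partial_t+i\mathcal H)u\|\lesssim B\lambda^{\epsilon-s}.
\]
\end{lemma}

\begin{proof}
The first bound is clear. Apply $P_\lambda$ to \eqref{sys}. The standard commutator estimate \cite[Lemma 2.100]{BCD} gives
\[
\|[P_\lambda,\mathcal A^j(U)]\partial_jU\|\lesssim\lambda^{-s}\|\nabla U\|_\infty\|U-\bar U\|_{H^s}.
\]
Replacing $\mathcal A^j(U)\partial_jU_\lambda$ by $\mathcal A^j(G)\partial_jU_\lambda$ costs $O(B\nu^{-1}\lambda^{1-s})$. In the localized equation $\mathcal P$ may be cut off to $|k|\simeq\lambda$, so \eqref{calc} gives
\[
\|\partial_tU_\lambda+iL(G,D)U_\lambda\|\lesssim B\lambda^{\epsilon-s}.
\]
Now apply $\Op(\chi_0\pi_+)$, whose time derivative has norm $O(B\log\lambda)$. The result follows from \eqref{calc}, \eqref{proj} and $U_\lambda=\Pi(D)U_\lambda$.
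\end{proof}

\subsection{Second derivatives tangent to a front}

We describe fronts as graphs $x_1=\varphi(t,x_2)$. A front of slope $p$ has conormal $(1,-p)$ and tangent $e=(p,1)$. Put
\be\label{hV}
h(U,p)=\tau(U,(1,-p)),\qquad V(U,p)=\nabla_k\tau(U,(1,-p))=(h-ph_p,\,-h_p).
\ee
We write $\partial_eG=e\cdot\nabla G$ and $\partial_e^2G=\nabla^2G[e,e]$. By \eqref{convex}, $h_{pp}>0$. Since $\tau=k_1h(U,-k_2/k_1)$ for $k_1>0$, Taylor's formula gives
\be\label{taylor}
\tau(U,k)=V(U,p)\cdot k+(e\cdot k)^2\,r(U,p,k)\qquad(k_1>0),
\ee
where $r$ is smooth, positive, and homogeneous of degree $-1$.

\begin{lemma}\label{normal}
There is a smooth real function $K(t,x,p)$, defined for $|p|\le4$, such that
\begin{gather*}
|\partial_x^\alpha\partial_p^jK|\lesssim_{\alpha,j}\nu^{|\alpha|}B\log\lambda,\\
\big|(\partial_t+V(G,p)\cdot\nabla)K-h_U(G,p)\cdot\partial_e^2G\big|\lesssim(B\log\lambda)^2 .
\end{gather*}
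\end{lemma}

\begin{proof}
The function $\tau-V\cdot k$ is convex and nonnegative in $k$, so its zero set is a convex cone. By \eqref{taylor}, this cone contains $(1,-p)$ and no nearby direction. At $-(1,-p)$ the function equals $2c>0$. Hence it vanishes only on the half line through $(1,-p)$, and \eqref{taylor} shows that the quotient \eqref{quot} is smooth in $(U,p,k)$ for $k\neq0$. Replacing $k$ by $-k$ gives the same conclusion for $\tau_-$. Thus
\[
\mathcal M(U,p,k)=-i\sum_\pm\frac{(e\cdot k)^2}{\tau_\pm-V\cdot k}\,\pi_\pm
\]
is smooth and homogeneous of degree one, and $\mathcal M(U,p,-k)=\overline{\mathcal M(U,p,k)}$. By \eqref{proj},
\be\label{Mid}
\mathcal M\,(-iL+iV\cdot k)\,\Pi=-(e\cdot k)^2(\Pi-\pi_0).
\ee
Define
\[
K=h_U(G,p)\cdot\sum_{1<\mu\le\nu}\mathcal M(G,p,D)U_\mu .
\]
The first estimate follows from $\|U_\mu\|_\infty\lesssim B/\mu$ and Bernstein's inequality.

Now apply $\partial_t+V\cdot\nabla$. By \eqref{G}, the terms in which the derivative falls on $G$ are $O(B^2\log^2\lambda)$. For the other terms fix $(t,x)$, put $U_*=G(t,x)$, and write
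\[
\partial_tU=-iL(U_*,D)U-\mathcal P\big(\mathcal A^j(U)-\mathcal A^j(U_*)\big)\partial_jU .
\]
The function to which $\mathcal P$ is applied is $O(B^2(|x-x'|+\nu^{-1}))$ at $x'$. The kernel of $\mathcal M\mathcal PP_\mu$ has mass $O(\mu)$ and decays rapidly at scale $1/\mu$, so this function contributes $O(B^2)$. By \eqref{Mid} and Lemma~\ref{zero}, at the point $(t,x)$ we obtain
\[
\mathcal M(U_*,p,D)\big(\partial_t+V(U_*,p)\cdot\nabla\big)U_\mu=\partial_e^2U_\mu+O(B^2).
\]
Sum over $\mu$ and use $\partial_e^2U_{\le1}=O(1)$.
\end{proof}

\section{Strichartz estimates}\label{sec:str}

This section is independent of elasticity. Let $\tau(U,k)$ be real, smooth for $k\ne0$ and for $U$ near a compact set $\mathcal U$, and positively homogeneous of degree one in $k$. Define $h$ and $V$ by \eqref{hV} and $\mathcal H$ by \eqref{H}, and assume $h_{pp}>0$.

\begin{proposition}\label{strich}
Fix $0<\epsilon<1$. Let $\lambda>0$ and $\delta=\lambda^{-\epsilon}$. Let $G:[0,1]\times\R^2\to\mathcal U$ and $K(t,x,p)$, $|p|\le4$, be smooth and real. Suppose that, for a continuous function $\mathsf B(t)\ge0$ and all $\alpha,j$,
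\begin{gather}
|\partial_x^\alpha G|\lesssim(\delta\lambda)^{|\alpha|},\qquad
|\partial_x^\alpha\nabla G|+|\partial_x^\alpha\partial_p^jK|\lesssim\mathsf B\,(\delta\lambda)^{|\alpha|},\label{G1}\\
\big|(\partial_t+V(G,p)\cdot\nabla)K-h_U(G,p)\cdot\partial_e^2G\big|\lesssim\mathsf B^2,\qquad
\|\mathsf B\|_{L^3(0,1)}\lesssim\delta^2 .\label{G2}
\end{gather}
Then, for every $\chi\in C_c^\infty(\Omega)$,
\be\label{str}
\|\chi(D/\lambda)u\|_{L^4L^\infty}\lesssim\lambda^{3/4}\big(\|u\|_{L^\infty L^2}+\|(\partial_t+i\mathcal H)u\|_{L^1L^2}\big).
\ee
\end{proposition}

For bounded $\lambda$ this is Bernstein's inequality, so we take $\lambda$ large. Choose $t_0\in[0,1]$ with $\mathsf B(t_0)\lesssim\delta^2$, and put
\be\label{wbeta}
w=(\delta\lambda)^{-1/2},\qquad\beta(t)=1+\mathsf B(t)/\delta .
\ee
Then $\lambda^{-1}\le w\le1$, $\mathsf B\le\delta\beta$ and $\int\beta^3dt\lesssim1$. The packets will have thickness $1/\lambda$ and width $w$. We often write $y$ for $x_2$, and we identify a cutoff $\chi$ with the operator $\chi(D/\lambda)$.

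\subsection{Rays and fronts}

The fronts solve
\be\label{eik}
\varphi_t=h\big(G(t,\varphi,y),\varphi_y\big),\qquad\varphi(t_0,y)=a+qy,\qquad a\in\R,\quad|q|\le2 .
\ee
The characteristics of this equation, which we call rays, satisfy
\be\label{rays}
\dot x=V(G,p),\qquad\dot p=h_U\cdot\partial_eG .
\ee
We label them by $z=(a,q,y_0)$. The ray $(x_z(t),p_z(t))$ starts at time $t_0$ from $x=(a+qy_0,y_0)$ and $p=q$. We denote the second coordinate of $x_z$ by $y_z$.

Along a ray $|p-q|\lesssim\delta^2$. The vector field \eqref{rays} has divergence $O(\mathsf B)$. Hence, at each time,
\be\label{jac}
z\mapsto(x_z(t),p_z(t))\quad\text{is injective, with Jacobian of size}\simeq1 .
\ee

Let $(x_1',y',p')$ be the derivative of a family of rays with respect to a parameter. Put $\alpha_1=h_{pU}\cdot\partial_eG$ and $\alpha_2=h_U\cdot\partial_1G$. Both are $O(\mathsf B)$. Linearizing \eqref{rays} gives
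\[
\frac d{dt}(x_1'-py')=\alpha_2\,(x_1'-py').
\]
So if $x_1'=py'$ at one time, this holds at all times, and then
\be\label{jacobi}
\dot y'=-h_{pp}\,p'-\alpha_1y',\qquad\dot p'=(\alpha_1+\alpha_2)p'+\mathcal R\,y',
\ee
where $\mathcal R=h_{UU}[\partial_eG,\partial_eG]+h_U\cdot\partial_e^2G$.

\begin{lemma}\label{fronts}
Problem \eqref{eik} has a smooth solution on $[0,1]\times\R$, and $\partial y_z/\partial y_0\simeq1$. Let $\mathcal L=\partial_t-h_p\partial_y$ be the derivative along its rays. Then
\be\label{kappa}
\varphi_{yy}=K(t,\varphi,y,\varphi_y)+\varrho,\qquad|\varrho|\lesssim\delta^2,\qquad|\mathcal L\varrho|\lesssim\delta^2\beta^2 .
\ee
\end{lemma}

\begin{proof}
Use $y_0$ as the parameter. At time $t_0$ we have $x_1'=py'$, $y'=1$ and $p'=0$. As long as $y'>0$, \eqref{jacobi} shows that $\kappa=p'/y'$ satisfies
\be\label{riccati}
\dot\kappa=h_{pp}\kappa^2+(2\alpha_1+\alpha_2)\kappa+\mathcal R,\qquad\kappa(t_0)=0 .
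\ee
By \eqref{G1}, \eqref{G2} and $\dot p=O(\mathsf B)$, the derivative of $K$ along the ray is $\mathcal R+O(\mathsf B^2)$. Therefore $\varrho=\kappa-K$ satisfies
\[
|\dot\varrho|\lesssim\mathsf B^2+\varrho^2,\qquad|\varrho(t_0)|\lesssim\delta^2.
\]
A continuity argument gives $|\varrho|\lesssim\delta^2$. Then $\dot y'=-(h_{pp}\kappa+\alpha_1)y'$ gives $y'\simeq1$, so $y'$ never vanishes. Thus $y_0\mapsto y_z(t)$ is a diffeomorphism of $\R$. The method of characteristics produces $\varphi$, with $\varphi_y=p$ and $\varphi_{yy}=\kappa$.
\end{proof}

We write $\varphi_z$ for the front containing the ray $z$. For a fixed constant $C_1$, define
\[
\mathcal Z(t,x)=\big\{z:\ |x_1-\varphi_z(t,x_2)|\le C_1/\lambda,\ \ |x_2-y_z(t)|\le2w\big\}.
\]

\begin{lemma}\label{overlap}
For $t\ne\bar t$ and all $x,\bar x$,
\[
|\mathcal Z(t,x)\cap\mathcal Z(\bar t,\bar x)|\lesssim\frac w\lambda\,(\lambda|t-\bar t|)^{-1/2}.
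\]
\end{lemma}

\begin{proof}
Assume $\bar t>t$. The derivatives $\varphi_a$ and $\varphi_q$ both solve $\mathcal Lf=\alpha_2f$, with initial values $1$ and $y$. Hence
\[
\varphi_a\simeq1,\qquad\varphi_q=y_0\,\varphi_a .
\]
Here $y_0=y_0(t,y)$ is the label of the ray of the front passing over $(t,y)$, and $\partial_yy_0\simeq1$.

For each $q$ there is exactly one $a(q)$ whose front passes through $(t,x)$, and $a'(q)=-y_0(t,x_2)$. Put
\[
n(q)=\varphi(\bar t,\bar x_2;a(q),q)-\bar x_1 .
\]
If $(a,q,y_0)$ lies in the intersection, then $|a-a(q)|\lesssim1/\lambda$ and $|n(q)|\lesssim1/\lambda$. For fixed $a$ and $q$, the label $y_0$ lies in an interval of length $O(w)$. It therefore suffices to show that
\be\label{sub}
|\{q:|n(q)|\lesssim1/\lambda\}|\lesssim(\lambda(\bar t-t))^{-1/2}.
\ee

Consider the ray through $(t,x)$ on the front $(a(q),q)$, and let $\bar y(q)$ be its second coordinate at time $\bar t$. Then
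\[
n'(q)=\varphi_a\,\big(y_0(\bar t,\bar x_2)-y_0(\bar t,\bar y(q))\big).
\]
This is $\bar x_2-\bar y(q)$ multiplied by a positive factor of size $\simeq1$.

Differentiate this family of rays in $q$. At time $t$ we have $x_1'=y'=0$, so \eqref{jacobi} applies. Put $\varpi=p'-\kappa y'$, with $\kappa$ as in \eqref{riccati}. Then
\[
\dot\varpi=(\alpha_1+\alpha_2+h_{pp}\kappa)\varpi,\qquad\varpi(t_0)=1,\qquad
\dot y'=-h_{pp}\varpi-(\alpha_1+h_{pp}\kappa)y' .
\]
Thus $\varpi\simeq1$. Since $h_{pp}\simeq1$ and $y'(t)=0$, we get $-d\bar y/dq\simeq\bar t-t$. Consequently there is $q_*\in[-2,2]$ such that $n$ is monotone on each side of $q_*$ and $|n'(q)|\gtrsim(\bar t-t)|q-q_*|$. This implies \eqref{sub}.
\end{proof}

\subsection{A Bessel inequality}

In the next lemma the time is fixed, and a point $z=(x,p)$ ranges over a measurable subset of $\R^2\times[-3,3]$. By \eqref{jac} the lemma applies equally to our labels.

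\begin{lemma}\label{bessel}
Let $\beta\ge1$. Let $\psi_z$, $b_z$ and $\vartheta_z$ be $C^1$ functions on $|y-x_2|\le w$, measurable in $z$, with $\psi_z\in C^2$, with $\vartheta_z$ vector valued, and with $b_z$ vanishing at the endpoints. Assume that
\[
\begin{gathered}
\psi_z(x_2)=x_1,\qquad\psi_z'(x_2)=p,\qquad|\psi_z'|\lesssim1,\qquad|\psi_z''|\lesssim\delta\beta,\\
|b_z|+|\vartheta_z|\lesssim1,\qquad|b_z'|+|\vartheta_z'|\lesssim\beta/w .
\end{gathered}
\]
Let $a(x,\vartheta,k)$ be independent of $z$, and let
\[
|\partial_x^\alpha\partial_\vartheta^j\partial_k^la|\lesssim_{\alpha,j,l}(\delta\lambda)^{|\alpha|}
\]
for $k$ in a fixed neighborhood of $\bar\Omega$ and $\vartheta$ in a fixed neighborhood of a box containing the values of $\vartheta_z$. If $\hat f$ is supported in $\lambda\Omega$, then
\be\label{bes}
\Big\|\int b_z(y)\,\big(a(\cdot,\vartheta_z(y),D/\lambda)f\big)(\psi_z(y),y)\,dy\Big\|_{L^2_z}\lesssim\beta\,(w/\lambda)^{1/2}\|f\| .
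\ee
\end{lemma}

\begin{proof}
The curve with label $z$ stays within a bounded distance of $x$. The local Sobolev inequality therefore gives, for any $f$, the crude bound
\be\label{crude}
\Big\|\int_{|y-x_2|\le w}|f(\psi_z(y),y)|\,dy\Big\|_{L^2_z}\lesssim\|f\|_{H^2}.
\ee

Cut off $a$ in $(\vartheta,k)$ and expand it in a Fourier series in these variables. The coefficients decay rapidly. The exponentials in $\vartheta_z$ can be absorbed into $b_z$, and those in $k$ only translate $f$. So we may take $a=g(x)$. Split $g$ into a part with frequencies $|k|\le\lambda/8$ and a remainder. The remainder is $O(\lambda^{-N})$ for every $N$, and \eqref{crude} disposes of it. Absorb the other part into $f$. It remains to treat $a=1$, with $\hat f$ supported in $\lambda/8\le k_1\le5\lambda$.

Choose a Schwartz function $\varsigma$ on $\R$ with $\hat\varsigma=1$ on $[-5,5]$. Put
\[
\eta_z(y)=\psi_z(x_2+y)-x_1-py,\qquad g_z(\eta,y)=b_z(x_2+y)\,\lambda\varsigma\big(\lambda(\eta_z(y)-\eta)\big),
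\]
and extend $g_z$ by zero to $|y|>w$. The integral in \eqref{bes} equals
\[
\iint g_z(\eta,y)f(x_1+py+\eta,x_2+y)\,d\eta\,dy .
\]
Since $\delta w^2=1/\lambda$, we have $|\lambda\eta_z|\lesssim\beta$ and $|\lambda\eta_z'|\lesssim\beta/w$. Writing $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$, we obtain
\[
\iint\langle\lambda\eta/\beta\rangle^2\big(|g_z|^2+(w/\beta)^2|\partial_yg_z|^2\big)\,d\eta\,dy\lesssim\lambda w .
\]
By Plancherel's theorem in $y$ and the Cauchy--Schwarz inequality, the square of the integral in \eqref{bes} is bounded by a constant times
\be\label{CS}
\lambda w\iint\frac{|I(z,\eta,\zeta)|^2\,d\eta\,d\zeta}{\langle\lambda\eta/\beta\rangle^2\langle w\zeta/\beta\rangle^2},\qquad
I=\int_{-w}^we^{i\zeta y}f(x_1+py+\eta,x_2+y)\,dy .
\ee
As a function of $x$, $I$ has Fourier transform $e^{ik_1\eta}\hat f(k)\int_{-w}^we^{i(\zeta+k_2+pk_1)y}dy$. Integrating its square over all $p\in\R$ gives, uniformly in $\eta$ and $\zeta$,
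\[
\iint|I|^2\,dx\,dp\lesssim w\int\frac{|\hat f(k)|^2}{|k_1|}\,dk\lesssim\frac w\lambda\|f\|^2 .
\]
The integral of \eqref{CS} over $z$ is therefore at most a constant times $\lambda w\cdot\frac\beta\lambda\cdot\frac\beta w\cdot\frac w\lambda\|f\|^2$.
\end{proof}

The amplitude $b_z$ may depend arbitrarily on $z$, but must be regular at the scale $w/\beta$. The factor $a$ may oscillate almost at the scale $1/\lambda$, but must not depend on $z$. The remainder $\varrho$ in \eqref{kappa} is not known to have either property, and this is why we remove it.

\subsection{Displaced fronts}

For each ray define $\Theta=\Theta_z(t,y)$ and $\psi=\psi_z(t,y)$ by
\[
\Theta_{yy}=\varrho,\qquad\Theta=\Theta_y=0\ \text{ at }y=y_z(t),\qquad\psi=\varphi_z-\Theta .
\]
Then
\be\label{psiyy}
\psi_{yy}=K(t,\psi+\Theta,y,\varphi_y).
\ee
We claim that, for $|y-y_z(t)|\le w$,
\be\label{Theta}
|\Theta|+w|\Theta_y|\lesssim\delta/\lambda,\qquad
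|\mathcal L\Theta|+w|\partial_y\mathcal L\Theta|\lesssim\delta\beta^2/\lambda .
\ee
Here $\mathcal L$ still refers to the exact front. The first bound follows from $|\varrho|\lesssim\delta^2$ and $\delta^2w^2=\delta/\lambda$.

For the second, note that $[\partial_y,\mathcal L]=O(\delta\beta)\partial_y$ by \eqref{kappa}. Hence
\[
\partial_y\mathcal L\Theta_y=\mathcal L\varrho+O(\delta\beta)\varrho=O(\delta^2\beta^2),\qquad
\partial_y\mathcal L\Theta=\mathcal L\Theta_y+O(\delta\beta)\Theta_y .
\]
Both $\mathcal L\Theta_y$ and $\mathcal L\Theta$ vanish on the ray. Two integrations in $y$ prove the claim.

Fix a nonnegative $b\in C_c^\infty(-1,1)$, not identically zero, and put $b_z(t,y)=b((y-y_z(t))/w)$. Define
\[
(R(t)f)(z)=\int b_z(t,y)\,f(\psi_z(t,y),y)\,dy .
\]

\begin{lemma}\label{error}
If $\hat f$ is supported in $\lambda\Omega$, then
\[
\|\dot R(t)f-iR(t)\mathcal Hf\|_{L^2_z}\lesssim\delta\,\beta(t)^3\,(w/\lambda)^{1/2}\|f\| .
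\]
\end{lemma}

\begin{proof}
We evaluate functions at $x=(\psi,y)$ and $p=\psi_y$, and write $d/dy$ for the derivative along this curve. For a symbol $a(U,p,k)$, let $[a]$ be the value of $a(G,p,D)f$ on the curve. By \eqref{taylor} and \eqref{hV},
\[
i\mathcal Hf=h\,\partial_1f-h_p\frac{df}{dy}-i\,[(ie\cdot k)^2r].
\]
After an integration by parts,
\be\label{three}
\dot Rf-iR\mathcal Hf=\int b_z(\psi_t-h)\,\partial_1f\,dy
+\int\Big(\partial_tb_z-\frac d{dy}(h_pb_z)\Big)f\,dy
+i\int b_z[(ie\cdot k)^2r]\,dy .
\ee
We show that each term is $\delta\beta^2$ times a sum of integrals of the form \eqref{bes}, with
\[
\vartheta_z=(\psi_y,\varphi_y,\lambda\Theta).
\]
By \eqref{kappa}, \eqref{psiyy} and \eqref{Theta}, $\psi_z$ and $\vartheta_z$ satisfy the hypotheses of Lemma~\ref{bessel}.

Call a function on the curves \emph{common} if it has the form $a(x,\vartheta_z)$ with $a$ as in that lemma. By \eqref{G1}, smooth functions of $G(x)$, of $G(x_1+\Theta,x_2)$ and of the two slopes are common. So are $\nabla G/(\delta\beta)$ and, by \eqref{psiyy}, $\psi_{yy}/(\delta\beta)$. The shift by $\Theta=\vartheta_3/\lambda$ is harmless, since each derivative in $\vartheta_3$ produces a factor $O(\delta)$.

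\emph{First term.} By \eqref{eik}, $\psi_t=h(G(t,\varphi,y),\varphi_y)-\Theta_t$. Expand first in the slope and then in the position. This gives
\[
\psi_t-h=-\mathcal L\Theta+\Theta_y^2\,g_1+\Theta\,g_2,
\]
where
\begin{align*}
g_1&=-\int_0^1(1-\theta)\,h_{pp}\big(G(t,\psi+\Theta,y),\varphi_y-\theta\Theta_y\big)\,d\theta,\\
g_2&=\int_0^1\big(h_U(G,\psi_y)\cdot\partial_1G\big)(t,\psi+\theta\Theta,y)\,d\theta .
\end{align*}
The functions $g_1$ and $g_2/(\delta\beta)$ are common. The derivative $\partial_1$ on $f$ contributes a factor $\lambda$. By \eqref{Theta}, the amplitudes $\lambda b_z\mathcal L\Theta$, $\lambda b_z\Theta_y^2$ and $\lambda b_z\Theta$ are of size $\delta\beta^2$, $\delta^3$ and $\delta$ respectively. Their $y$ derivatives obey the same bounds multiplied by $1/w$. So the first term has the required form.

\emph{Second term.} On the ray the two fronts are tangent. Hence $\partial_tb_z=h_p|_{y=y_z}\,\partial_yb_z$, and
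\[
\partial_tb_z-\frac d{dy}(h_pb_z)=\big(h_p|_{y=y_z}-h_p\big)\partial_yb_z-b_z\frac{dh_p}{dy}.
\]
The function $dh_p/dy=h_{pp}\psi_{yy}+h_{pU}\cdot\partial_eG$ is $\delta\beta$ times a common function. In particular, the first product on the right is $O(\delta\beta)$ and has derivative $O(\delta\beta/w)$, so it may serve as an amplitude.

\emph{Third term.} For any symbol $a(U,p,k)$ the chain rule gives
\[
\frac d{dy}[a]=[i(e\cdot k)a]+[a^\sharp],\qquad a^\sharp=a_U\cdot\partial_eG+a_p\,\psi_{yy}.
\]
Apply this to $r_1=i(e\cdot k)r$ and then to $r$, integrating by parts each time:
\[
\int b_z[(ie\cdot k)^2r]\,dy=\int\Big(\partial_y^2b_z\,[r]+\partial_yb_z\,[r^\sharp]-b_z\,[r_1^\sharp]\Big)dy .
\]
The symbols $r$ and $r_1$ have degrees $-1$ and $0$. So these three terms have the form \eqref{bes}, with factors $1/(\lambda w^2)=\delta$, $\delta\beta/(\lambda w)$ and $\delta\beta$ respectively.
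\end{proof}

\subsection{The parametrix}

\begin{lemma}\label{param}
Let $\chi\in C_c^\infty(\Omega)$ and $f\in L^2$. There is a function $\tilde u$ on $[0,1]\times\R^2$ such that
\[
\|\tilde u(t_0)-\chi f\|+\|(\partial_t+i\mathcal H)\tilde u\|_{L^1L^2}\lesssim\delta\|f\|,\qquad
\|\tilde u\|_{L^4L^\infty}\lesssim\lambda^{3/4}\|f\| .
\]
\end{lemma}

\begin{proof}
Choose real $\chi_1,\chi_2\in C_c^\infty(\Omega)$, with $\chi_1=1$ near the support of $\chi$ and $\chi_2=1$ near the support of $\chi_1$. We take
\[
\tilde u(t)=(R(t)\chi_1)^*g
\]
for a function $g\in L^2_z$ independent of $t$.

\emph{Initial data.} Let $R_0$ be defined like $R(t_0)$, but with the straight lines $\varphi_z(t_0,\cdot)$ in place of $\psi_z$. Then $R_0^*R_0$ is the Fourier multiplier
\[
n(k)=\int_{-2}^2w^2|\hat b(w(k_2+qk_1))|^2\,dq .
\]
On $\lambda\Omega$ we have $n\simeq w/\lambda$. Put $g=R_0\,n(D)^{-1}\chi f$. Then
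\be\label{g}
(R_0\chi_1)^*g=\chi f,\qquad\|g\|_{L^2_z}\lesssim(\lambda/w)^{1/2}\|f\| .
\ee
For any smooth $f'$,
\[
(R(t_0)-R_0)f'=-\int_0^1\!\!\int b_z\,\Theta\;\partial_1f'(\varphi_z-\theta\Theta,y)\,dy\,d\theta .
\]
By \eqref{Theta} and Lemma~\ref{bessel} with $\beta=1$, the operator $(R(t_0)-R_0)\chi_1$ has norm $O(\delta(w/\lambda)^{1/2})$. This proves the estimate at time $t_0$.

\emph{The equation.} We have
\[
(\partial_t+i\mathcal H)\tilde u=(\dot R\chi_1-iR\chi_1\mathcal H^*)^*g .
\]
Moreover,
\[
R\chi_1\mathcal H^*=R\mathcal H\chi_1+R\chi_2(\chi_1\mathcal H^*-\mathcal H\chi_1)-R(1-\chi_2)\mathcal H\chi_1 .
\]
By \eqref{calc} and Lemma~\ref{bessel}, the middle term has norm $O(\delta\beta^2(w/\lambda)^{1/2})$. By \eqref{G1}, the $x$-frequencies of the symbol of $\mathcal H$ that exceed any fixed multiple of $\lambda$ are negligible. Hence $(1-\chi_2)\mathcal H\chi_1$ maps $L^2$ to $H^2$ with norm $O(\lambda^{-N})$, and \eqref{crude} controls the last term. Lemma~\ref{error} and \eqref{g} now give
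\[
\|(\partial_t+i\mathcal H)\tilde u(t)\|\lesssim\delta\beta(t)^3\|f\| ,
\]
and $\int\beta^3dt\lesssim1$.

\emph{The $L^4L^\infty$ bound.} The function $\tilde u(t)$ is the convolution of $\lambda^2\check\chi_1(\lambda\,\cdot)$ with a superposition of measures on the displaced fronts. Divide the plane into squares of side $1/\lambda$. Each curve has length $O(1/\lambda)$ in a square. By \eqref{Theta}, a curve meets the square with center $x$ only if $z\in\mathcal Z(t,x)$, provided $C_1$ is large enough. Therefore
\[
\|\tilde u(t)\|_\infty\lesssim\lambda\sup_x\int_{\mathcal Z(t,x)}|g|\,dz ,
\]
where $x$ runs over the centers. Let $x(t)$ be a measurable choice of centers, and let $0\le\gamma\in L^{4/3}(0,1)$. Lemma~\ref{overlap} and the Hardy--Littlewood--Sobolev inequality give
\[
\Big\|\int\gamma(t)\mathbf 1_{\mathcal Z(t,x(t))}\,dt\Big\|_{L^2_z}^2
\lesssim\frac w\lambda\iint\frac{\gamma(t)\gamma(\bar t)}{(\lambda|t-\bar t|)^{1/2}}\,dt\,d\bar t
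\lesssim\frac w\lambda\,\lambda^{-1/2}\|\gamma\|_{L^{4/3}}^2 .
\]
By duality, $\|\tilde u\|_{L^4L^\infty}\lesssim\lambda^{3/4}(w/\lambda)^{1/2}\|g\|_{L^2_z}$. Now use \eqref{g}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{strich}]
By \eqref{calc}, $\|\mathcal H-\mathcal H^*\|\lesssim\mathsf B$. So the propagator $S(t,t')$ of $\partial_t+i\mathcal H$ is uniformly bounded on $L^2$. Let $\mathcal N(\chi)$ be the norm of $f\mapsto\chi S(\cdot,t_0)f$ from $L^2$ to $L^4L^\infty$. Since $S(t,t')=S(t,t_0)S(t_0,t')$, Duhamel's formula and Minkowski's inequality give
\be\label{duh}
\|\chi u\|_{L^4L^\infty}\lesssim\mathcal N(\chi)\big(\|u(t_0)\|+\|(\partial_t+i\mathcal H)u\|_{L^1L^2}\big).
\ee

Given $f$, take $\tilde u$ from Lemma~\ref{param} and put $u=\chi S(\cdot,t_0)f-\tilde u$. Since $\|[\mathcal H,\chi]\|\lesssim\mathsf B$, the bracket in \eqref{duh} is $O(\delta\|f\|)$ for this $u$. If $\chi_1\in C_c^\infty(\Omega)$ equals $1$ on the support of $\chi$, then $\chi S(\cdot,t_0)f=\chi_1\tilde u+\chi_1u$. Hence
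\[
\mathcal N(\chi)\lesssim\lambda^{3/4}+\delta\,\mathcal N(\chi_1).
\]
Iterate this a fixed number $j\ge1/(4\epsilon)$ of times. For the last cutoff use Bernstein's bound $\mathcal N\lesssim\lambda$. Since $\delta^j\lambda\le\lambda^{3/4}$, we obtain $\mathcal N(\chi)\lesssim\lambda^{3/4}$, and \eqref{duh} gives \eqref{str}.
\end{proof}

\section{Below the critical regularity: $s>7/4$}\label{sec:low}

\subsection{A priori estimates}

\begin{proposition}\label{apriori}
Under the assumptions \eqref{boot},
\[
\|\nabla U\|_{L^4([0,T];L^\infty)}\le C(s,M,\mathcal Y).
\]
\end{proposition}

\begin{proof}
We return to the notation of Section~\ref{sec:inter}. Bounded frequencies are controlled by Bernstein's inequality, so let $\lambda$ be large. By \eqref{proj} and Lemma~\ref{zero},
\[
U_\lambda=2\operatorname{Re}\pi_+(G,D)U_\lambda+O(\nu^{-3/2}),\qquad\nu^{-3/2}\lesssim\lambda^{-5/4}.
\]
Divide the frequency annulus into a fixed number of narrow sectors. A rotation of the coordinates preserves all our hypotheses. So it suffices to estimate $u=\Op(\chi_0\pi_+)U_\lambda$ with $\chi_0\in C_c^\infty(\Omega)$. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on the support of $\chi_0$. By \eqref{calc} and \eqref{G},
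\[
\|u-\chi(D/\lambda)u\|_\infty\lesssim\lambda^{-3/4}\|U_\lambda\|_\infty\lesssim\lambda^{-3/2}.
\]

Divide $[0,T]$ into $\lceil\lambda^{4\epsilon}\rceil$ intervals of equal length $\ell\le\lambda^{-4\epsilon}$. On one such interval $J=[t_J,t_J+\ell]$ take $K$ from Lemma~\ref{normal}, and consider
\[
G(t_J+\ell t,\ell x),\qquad\ell K(t_J+\ell t,\ell x,p),\qquad\mathsf B(t)=\ell B(t_J+\ell t)\log\lambda .
\]
The rescaled frequency is $\ell\lambda$, and $\delta=(\ell\lambda)^{-\epsilon}\ge\lambda^{-\epsilon}$. We have $\ell\nu\lesssim\delta\ell\lambda$ and
\[
\|\mathsf B\|_{L^3(0,1)}\le\ell^{2/3}\log\lambda\lesssim\delta^2 .
\]
So \eqref{G1} and \eqref{G2} hold. The estimate \eqref{str} is invariant under this rescaling. Applying it to each component of $u$ and using Lemma~\ref{half}, we get
\[
\|\chi(D/\lambda)u\|_{L^4(J;L^\infty)}\lesssim\lambda^{3/4+\epsilon-s}.
\]
Summing fourth powers over the intervals gives
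\[
\|\nabla U_\lambda\|_{L^4([0,T];L^\infty)}\lesssim\lambda^{7/4+2\epsilon-s}+\lambda^{-1/4}.
\]
This is summable over dyadic $\lambda$.
\end{proof}

\subsection{Low regularity well-posedness}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal Y$ consist of the inverses of a compact neighborhood of $\mathcal C$ in $\mathcal G$.

\emph{Smooth data.} Since $H^s\subset C^{3/4}$, there is $r_0=r_0(R)$ such that $Y(0)$ oscillates by at most $c_0/2$ on discs of radius $r_0$. Put $M=4C_0R$, with $C_0\ge1$ from Lemma~\ref{energy}. Suppose that \eqref{boot} holds on a subinterval $[0,T']$ of $[0,T]$. There we have
\[
\int B\,dt\le T^{2/3},\qquad\|Y(t)-Y(0)\|_\infty\le C(M)T^{2/3}.
\]
If $T$ is small, $Y$ stays in the relative interior of $\mathcal Y$ and is $r_0$-tame. Then \eqref{Hr} gives $\|U-\bar U\|_{H^s}\le M/2$. By Proposition~\ref{apriori} and H\"older's inequality,
\[
\int B^3dt\le C(M)T^{1/4}\le\frac12 .
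\]
By continuity and the continuation criterion, the solution exists and satisfies \eqref{boot} on an interval $[0,T]$ that depends only on $s$, $R$, $\mathcal C$ and $W$.

\emph{Rough data.} We use the method of Bona and Smith \cite{BS}, in the form with frequency envelopes described in \cite{IT}. Put
\be\label{env}
\gamma_j=\sum_{i\ge0}2^{-|i-j|/2}\|P_{2^i}(U_0-\bar U)\|_{H^s},
\ee
so that $\sum\gamma_j^2\lesssim R^2$. For $j\ge j_0(R)$, Lemma~\ref{reg} provides smooth admissible data $U_0^j$ that are bounded in $H^s$ and converge uniformly to $U_0$, at a rate depending only on $R$. After enlarging $\mathcal C$ slightly and increasing $R$ and $j_0$, the first step gives solutions $U^j$ on a common interval $[0,T]$. By Lemmas~\ref{energy} and~\ref{reg},
\be\label{Uj}
\|U^j-\bar U\|_{L^\infty H^{s+1}}\lesssim2^j\gamma_j,\qquad\|U^{j+1}-U^j\|_{L^\infty L^2}\lesssim2^{-js}\gamma_j .
\ee
Hence $\|P_{2^i}(U^{j+1}-U^j)\|_{L^\infty H^s}\lesssim2^{-|i-j|}\gamma_j$. By Young's inequality, $U^j-\bar U$ converges in $C([0,T];H^s)$, and the limit satisfies
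\be\label{tail}
\|U-U^j\|_{L^\infty H^s}^2\lesssim\sum_{i\ge j}\gamma_i^2 .
\ee
The limit is an admissible solution of \eqref{cons}. It inherits the bound of Proposition~\ref{apriori} by lower semicontinuity.

\emph{Uniqueness and continuous dependence.} For any solution in the class of the theorem, $F$ is uniformly continuous and takes values in a compact subset of $\mathcal G$. So \eqref{diff} applies, and gives uniqueness and the Lipschitz bound in $L^2$.

If $U_{0,n}\to U_0$ in $H^s$, the right side of \eqref{tail} tends to zero as $j\to\infty$, uniformly in $n$. Together with the first bound in \eqref{Uj}, this shows that the high frequencies of the solutions $U_n$ are uniformly small in $L^\infty H^s$. Since $U_n\to U$ in $L^\infty L^2$, the convergence holds in $L^\infty H^s$.
\end{proof}

\section{Sharpness}\label{sec:ill}

The mechanism is the steepening of an almost plane wave, as in the counterexamples of Lindblad \cite{Li} and of An, Chen and Yin \cite{ACY}. Finite propagation speed is not available here, so we use weakly nonlinear geometric optics instead.

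\subsection{The Burgers limit}

Assume the hypotheses of Theorem~\ref{ill}. After a rotation and a linear change of the labels $\xi$, we may take $A=I$ and $k_0=e_1$. Put
\[
r_\pm=(c_1e_2,\ \pm e_2\otimes e_1).
\]
Then $L(\bar U,e_1)r_\pm=\pm c_1r_\pm$. Differentiate \eqref{A} with respect to $U$ in the direction $r_\pm$. The first component of the velocity does not vary. The variation of $Y^T$ has range parallel to $e_1$ and is removed by $\mathbb P(e_1)$. The variation of $Y$ annihilates $e_2$. Only the variation of $D^2\Phi$ remains, and
\be\label{quad}
\mathcal P(e_1)\big(D\mathcal A^1(\bar U)r_\pm\big)r_\pm=(\Gamma e_2,0)=\Lambda(r_++r_-).
\ee
Here $\Lambda=\Gamma/(2c_1)$ and
\[
\Gamma=\frac{d^3}{d\theta^3}\Phi(I+\theta e_2\otimes e_1)\Big|_{\theta=0}=-\frac{d^3}{d\theta^3}W(I+\theta e_2\otimes e_1)\Big|_{\theta=0}\ne0 .
\]

Write $U(t,x)=\bar U+\varepsilon\,\mathsf U(\varepsilon t,x_1,\sigma x_2)$, with $\varepsilon$ and $\sigma$ small. Put $\partial^\sigma=(\partial_1,\sigma\partial_2)$ and $D^\sigma=-i\partial^\sigma$. In the new variables, which we again call $(t,x)$,
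\be\label{scaled}
\partial_t\mathsf U+\varepsilon^{-1}\mathcal P(D^\sigma)\mathcal A^j(\bar U+\varepsilon\mathsf U)\partial^\sigma_j\mathsf U=0 .
\ee
For a function $b$, let $b^\pm(t,x)=b\big(t,x\mp\varepsilon^{-1}t(c_1,\sigma c_2)\big)$.

\begin{lemma}\label{burgers}
Let $b$ be a smooth solution of $\partial_tb+\Lambda b\,\partial_1b=0$ on $[0,T_1]\times\R^2$, with $b(0)\in C_c^\infty$. Let $\varepsilon\to0$ and $\sigma^m/\varepsilon\to0$. The smooth solution of \eqref{scaled} with data
\[
\mathsf U(0)=\big(2c_1\mathbb P(D^\sigma)(b(0)e_2),\ 0\big)
\]
exists on $[0,T_1]$ for small $\varepsilon$, and $\mathsf U-r_+b^+-r_-b^-\to0$ in $C([0,T_1];L^2)$.
\end{lemma}

\begin{proof}
The energy estimates are uniform in $\varepsilon$ and $\sigma$. Indeed, in the derivation of \eqref{E}, and in the commutators with $\partial^\alpha$, the factor $\varepsilon^{-1}$ always multiplies a derivative of a function of $\bar U+\varepsilon\mathsf U$. Moreover, while $\varepsilon\|\mathsf U\|_\infty$ is small, Plancherel's theorem gives $E\simeq\|\dot U\|^2$ without a lower order term. Thus, while $\mathsf U$ is bounded in $W^{1,\infty}$, it is bounded in $H^3$. If $\mathsf U'$ is also bounded in $W^{1,\infty}$, satisfies $\Pi(D^\sigma)\mathsf U'=\mathsf U'$, and solves \eqref{scaled} with an error $\mathcal E$, then
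\be\label{stab}
\|\mathsf U-\mathsf U'\|_{L^\infty L^2}\lesssim\|\mathsf U(0)-\mathsf U'(0)\|+\|\mathcal E\|_{L^1L^2}.
\ee

Put $\omega(k)=\operatorname{sgn}(k_1)\,c(I,k)$. Let $r_\pm(k)$ be the image of $r_\pm$ under the projection of Section~\ref{sec:symbol} for the eigenvalue $\pm\omega(k)$ of $L(\bar U,k)$. These symbols are real, even and bounded. Let $b_N$ be the Fourier truncation of $b$ to $\{|k_1|\ge1/N,\ |k|\le N\}$. Define
\[
\mathsf U'=\sum_\pm\Big(r_\pm(D^\sigma)\,b_N^\pm\pm\frac{\varepsilon\Lambda}{4c_1}\,\Pi(D^\sigma)\big(r_\mp(b_N^\pm)^2\big)\Big).
\]
This function is bounded in $H^3$, uniformly in all the parameters.

We compute its error for fixed $N$. By \eqref{flat}, on the spectrum of $b_N$,
\[
\omega(k_1,\sigma k_2)=c_1k_1+c_2\sigma k_2+O(\sigma^m).
\]
So the terms of order $\varepsilon^{-1}$ leave a remainder $O(\sigma^m/\varepsilon)$.

In the terms of order one, we may replace each multiplier by its value at $\sigma=0$. The error tends to zero in $L^\infty L^2$, by dominated convergence and because multipliers commute with translations. Products of a $+$ wave and a $-$ wave tend to zero in $L^1L^2$, since the two waves separate at every positive time.

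By \eqref{quad}, the remaining quadratic terms are $\Lambda(r_++r_-)b_N^\pm\partial_1b_N^\pm$. The correctors in $\mathsf U'$ contribute $-\Lambda r_\mp b_N^\pm\partial_1b_N^\pm$. Hence
\[
\limsup_{\varepsilon\to0}\|\mathcal E\|_{L^1L^2}\lesssim\|\partial_tb_N+\Lambda b_N\partial_1b_N\|_{L^1L^2}.
\]
The right side tends to zero as $N\to\infty$.

Now let $N\to\infty$ sufficiently slowly as $\varepsilon\to0$. Then $\mathsf U'-r_+b^+-r_-b^-\to0$ in $L^\infty L^2$, and the right side of \eqref{stab} tends to zero. As long as $\|\mathsf U-\mathsf U'\|_{W^{1,\infty}}\le1$, interpolation between \eqref{stab} and the $H^3$ bound shows that this norm is $o(1)$. A continuity argument completes the proof.
\end{proof}

\subsection{Norm inflation}

\begin{proof}[Proof of Theorem~\ref{ill}]
Choose $b(0)\in C_c^\infty$ with $\Lambda\partial_1b(0)\ge-1$, with equality on an open set. The solution $b$ is smooth for $t<1$ and its $L^2$ norm is constant. The method of characteristics gives $\|\partial_1b(t)\|^2\gtrsim(1-t)^{-1}$. Since $s\ge1$, interpolation shows that $\||D_1|^sb(t)\|\to\infty$ as $t\to1$.

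Fix $T_1<1$ and apply Lemma~\ref{burgers}. After a translation, the velocity component $\mathsf v$ of $\mathsf U(T_1)$ converges weakly in $L^2$ to $c_1b(T_1)e_2$. Hence
\be\label{lsc}
\liminf\||D_1|^s\mathsf v\|\ge c_1\||D_1|^sb(T_1)\| .
\ee
Put $\lambda=1/(\eta\varepsilon)$ and consider the solution $U(\lambda t,\lambda x)$. It is admissible, it has $F(0)=I$, and it is smooth up to the time $t_1=\eta T_1<\eta$. With $\rho=\varepsilon\lambda^{s-1}\sigma^{-1/2}$, its velocity satisfies
\[
\|v(0)\|_{H^s}\le C\rho,\qquad\|v(t_1)\|_{H^s}\ge\rho\,\||D_1|^s\mathsf v\| ,
\]
where $C$ does not depend on $T_1$.

Choose $\sigma$ so that $C\rho=\eta/2$. Then $\sigma$ is a constant multiple of $\varepsilon^{2(2-s)}$. The requirement $\sigma^m/\varepsilon\to0$ holds because $s<2-\frac1{2m}$. By \eqref{lsc}, it remains to take $T_1$ close to $1$ and then $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{iso}]
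Put $\mu=k^\perp\cdot FF^Tk/|k|$. Then $|F_\theta|^2=|F|^2+2\mu\theta+|F^Tk|^2\theta^2$, so
\be\label{isoform}
c^2=2\mathcal W'|F^Tk|^2+4\mathcal W''\mu^2,\qquad
\frac{d^3}{d\theta^3}W(F_\theta)\Big|_{\theta=0}=12\mathcal W''\mu|F^Tk|^2+8\mathcal W'''\mu^3 .
\ee
For $F\in SO(2)$ the slowness curve is a circle, which proves (a).

For (b), take $A=I+\theta_0e_2\otimes e_1$ and $k_0=e_1$. Genuine nonlinearity means that the third derivative of $\mathcal W(2+\theta^2)$ at $\theta_0$ is not zero. If this derivative vanishes for all small $\theta_0$, then $\mathcal W$ is affine near $2$. Otherwise Theorem~\ref{ill} applies with $m=2$, for arbitrarily small $\theta_0$.

For (c), strong ellipticity is clear from \eqref{isoform}. If $FF^T=\operatorname{diag}(a,1/a)$, then
\[
c^2=4(a+a^{-1})(ak_1^2+a^{-1}k_2^2)+8(a-a^{-1})^2\,\frac{k_1^2k_2^2}{|k|^2}.
\]
Let $a\to\infty$. On the half line $k=(\theta,1)$, $\theta>0$, the function $c/(2a)$ converges locally in $C^2$ to
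\[
\theta\sqrt{1+\frac2{1+\theta^2}}=\sqrt3\,\Big(\theta-\frac{\theta^3}3+\cdots\Big).
\]
The limit is strictly concave for small $\theta>0$. So there is a smallest $a>1$ at which \eqref{convex} fails, say in the direction $k_0$.

For this $a$, the second derivative of $\theta\mapsto c(F,k_0+\theta k_0^\perp)$ is nonnegative and vanishes at $0$. Hence the third derivative vanishes at $0$ as well, and \eqref{flat} holds with $m=4$. The formula for $c^2$ shows that \eqref{convex} holds on both coordinate axes for every $a$. So $k_0$ lies on neither axis, and $\mu\ne0$. By \eqref{isoform} the wave is genuinely nonlinear, and Theorem~\ref{ill} applies.
\end{proof}

\appendix

\section{Smoothing of admissible data}

Mollification destroys the constraint $\det Y=1$. We restore it by Moser's deformation argument \cite{Mo}.

\begin{lemma}\label{reg}
Let $s>7/4$, and let $U_0=(v_0,Y_0)$ be admissible with $\|U_0-\bar U\|_{H^s}\le R$. Define $\gamma_j$ by \eqref{env}. For $j\ge j_0(R)$ there are smooth admissible data $U_0^j$ such that
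\[
\|U_0^j-U_0\|\lesssim2^{-js}\gamma_j,\qquad\|U_0^j-\bar U\|_{H^s}\lesssim1,\qquad\|U_0^j-\bar U\|_{H^{s+1}}\lesssim2^j\gamma_j .
\]
The constants, and $j_0$, depend only on $s$, $R$ and $A$.
\end{lemma}

\begin{proof}
Put $\lambda=2^j$ and $\varepsilon=\lambda^{-s}\gamma_j$. The truncation $(U_0)_{\le\lambda}$ satisfies the three bounds and the two linear constraints. We keep its velocity and correct $Y_1=(Y_0)_{\le\lambda}$.

The function $g=\det Y_1-1=\det Y_1-\det Y_0$ has frequencies $O(\lambda)$, and $\|g\|\lesssim\varepsilon$. Expand the determinants about $A^{-1}$. Then $g$ is the sum of a constant coefficient linear expression in $Y_1-Y_0$, which has no low frequencies, and a term that is $O(\varepsilon)$ in $L^1$. By the Bernstein and Hardy--Littlewood--Sobolev inequalities,
\[
\|g\|_\infty\lesssim\lambda\varepsilon,\qquad\|\nabla\Delta^{-1}g\|_4\lesssim\varepsilon,\qquad\|\nabla\Delta^{-1}g\|_\infty\lesssim\lambda^{1/2}\varepsilon .
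\]
For large $j$ we have $\lambda^{3/2}\varepsilon\ll1$. For $0\le\theta\le1$ put
\[
\rho=1+(1-\theta)g,\qquad X=\rho^{-1}\nabla\Delta^{-1}g .
\]
The Leibniz rule, Bernstein's inequality and interpolation give
\[
\|X\|_4\lesssim\varepsilon,\qquad\|\nabla X\|_\infty\lesssim1,\qquad\|\nabla X\|_{H^r}\lesssim_r\lambda^r\varepsilon\quad(r\ge0).
\]

Solve the linear transport equation
\[
\partial_\theta Y+X\cdot\nabla Y+Y\nabla X=0,\qquad Y|_{\theta=0}=Y_1 .
\]
The solution is smooth, bounded and curl free. Both $\det Y$ and $\rho$ solve $\partial_\theta f+\dive(fX)=0$, with the same initial value. Hence $\det Y=1$ at $\theta=1$.

The standard transport estimate is
\[
\frac d{d\theta}\|Y-A^{-1}\|_{H^r}\lesssim\|\nabla X\|_\infty\|Y-A^{-1}\|_{H^r}+\|Y\|_\infty\|\nabla X\|_{H^r}.
\]
It gives the required bounds for $r=s$ and $r=s+1$, and shows that $Y-A^{-1}$ lies in every $H^r$. Finally, $H^{s-1}\subset L^4$, so
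\[
\|\partial_\theta Y\|\lesssim\|X\|_4\|\nabla Y\|_4+\|\nabla X\|\lesssim\varepsilon .
\]
We take $U_0^j=\big((v_0)_{\le\lambda},\,Y|_{\theta=1}\big)$.
\end{proof}

\end{document}
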